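\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}
\title{The rationality threshold for singular quartic double spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the double cover of complex projective $n$-space branched along a quartic that is very general among those singular along a linear subspace of codimension $c$. It is rational if $\binom{c+1}{2}\leq n$. We prove that it is not $\A^1$-connected, and hence not stably rational, if $\binom{c+1}{2}\geq n+Cn^{1/3}$, where $C$ is an absolute constant. This solves the rationality and stable rationality problems for these varieties, for every $c$, in all dimensions outside a set of density zero. We also obtain the threshold for quartic hypersurfaces, up to two values of $c$.
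\end{abstract}

\maketitle

\section{Introduction}

A recurring question in birational geometry is how singular a variety of a given type must be in order to become rational. A cubic hypersurface with a double point is rational. In degree four, the natural way to impose singularities is along a linear subspace, since projection from it then gives a quadric bundle. When the subspace is large, the bundle has a section and the variety is rational. The problem is to decide whether anything less can make it rational, or even stably rational.

We work over $\CC$. Let $\Lambda\subset\PP^n$ be a linear subspace of codimension $c$, where $2\leq c\leq n+1$, and let $\mathcal P_{n,c}$ be the space of quartic forms singular along $\Lambda$. For $f\in\mathcal P_{n,c}$, put
\[
D_f=\{w^2=f\}\subset\PP(1^{n+1},2),\qquad H_f=\{f=0\}\subset\PP^n .
\]
We take $\Lambda$ to be a coordinate subspace, and call $f$ \emph{very general} if its coefficients in the monomial basis of $\mathcal P_{n,c}$ are algebraically independent over $\QQ$. A singular variety will be called $\A^1$-connected if its smooth projective models are (see Section~\ref{section R}).

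The problem has been much studied in small dimensions. Voisin \cite{Voisin} proved that very general quartic double solids with few nodes are not stably rational. Hassett, Pirutka and Tschinkel \cite{HPT} treated quartic double fourfolds by specializing to the case $(n,c)=(4,3)$. For quartic hypersurfaces of dimension $3$, $4$ and $5$, see \cite{CTP}, \cite{Totaro} and \cite{NO}. Schreieder \cite{Sch1,Sch2} obtained stably irrational quadric bundles and hypersurfaces in every dimension, and the bound for hypersurfaces was improved in \cite{LS}. In these constructions the degree grows with the dimension. Our main result keeps the degree equal to four and locates the point at which rationality sets in.

\begin{introtheorem}
\label{theorem double}
There is an absolute constant $C$ such that the following hold for very general $f\in\mathcal P_{n,c}$.
\begin{enumerate}[label=$(\alph*)$]
\item If $\binom{c+1}{2}\leq n$, then $D_f$ is rational.
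\item If $\binom{c+1}{2}\geq n+Cn^{1/3}$, then $D_f$ is not $\A^1$-connected.
\end{enumerate}
Consequently, for all $n$ outside a set of density zero and for every $c$, each of rationality, stable rationality, retract rationality and $\A^1$-connectedness of $D_f$ is equivalent to $\binom{c+1}{2}\leq n$.
\end{introtheorem}

Part $(a)$ is elementary. Part $(b)$ formally includes the case $\Lambda=\emptyset$, but our subject is the other end of the range, where $c$ is about $\sqrt{2n}$ and the quartic is as singular as possible. The theorem does not decide every pair $(n,c)$. It gives no irrationality statement for small $n$, and for large $n$ in the exceptional set it leaves one value of $c$ open.

The same degeneration applies to the branch divisor.

\begin{introtheorem}
\label{theorem quartic}
Let $f\in\mathcal P_{n,c}$ be very general. The quartic $H_f$ is rational if $\binom{c+1}{2}\leq n-c$, and it is not $\A^1$-connected if $\binom{c+1}{2}\geq n+Cn^{1/3}$.
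\end{introtheorem}

We degenerate an open subset of $D_f$ to a family of affine quadrics over a variety $W$ which is not uniruled, in such a way that the generic quadric has no rational point at infinity. A chain of rational curves starting over the generic point of $W$ can then neither move in $W$ nor leave the quadric. Several ingredients come from earlier work. The use of anisotropic forms to confine $R$-equivalence is due to Koll\'ar \cite[Section 5]{Kollar}. Trading an equation for a new variable goes back to Mori \cite{Mori}. Subforms of the generic Pfister form are central in \cite{Sch1,Sch2}, and specialization of universal $R$-triviality has recently been used in \cite{FL}.

The difficulty near the threshold is that almost every quadratic monomial in the equations of $\Lambda$ must occur as a coefficient of the anisotropic form. We therefore have to cut out $W$ while losing very few square classes.

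Section~\ref{section R} contains the specialization criterion. In Section~\ref{section complexes}, a Noether--Lefschetz argument provides a first anisotropic form which contains the term $w^2$. Section~\ref{section construction} enlarges this form and constructs $W$. The theorems are proved in Section~\ref{section proofs}.

\section{\texorpdfstring{$R$-equivalence and $\A^1$-connectedness}{R-equivalence and A1-connectedness}}
\label{section R}

\begin{definition}
Let $X$ be a proper scheme over a field $F$. The relation of \emph{$R$-equivalence} on $X(F)$ is generated by $\gamma(0)\sim\gamma(\infty)$, for $F$-morphisms $\gamma\colon\PP^1_F\to X$. We say that $X$ is \emph{universally $R$-trivial} if $X(L)/R$ is a singleton for every field extension $L/F$.
\end{definition}

For smooth proper varieties in characteristic $0$, universal $R$-triviality is equivalent to $\A^1$-connectedness \cite[Section 2.4]{AM}, and the reader may take it as the definition. It is a birational invariant. It holds for retract rational varieties, hence for stably rational ones \cite[Th\'eor\`eme 3.7]{CT}.

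We will use the following result of Koll\'ar and Madore; see \cite[Th\'eor\`eme 6.1]{CT}.

\begin{lemma}
\label{lemma specialization}
Let $\mathcal X$ be a proper scheme over an excellent discrete valuation ring with fraction field $L$ and residue field $F$. Then reduction induces a map $\mathcal X(L)/R\to\mathcal X(F)/R$.
\end{lemma}

From now on, $O=\CC[[\tau]]$ and $K=\CC((\tau))$.

\begin{proposition}
\label{proposition criterion}
Let $W$ be a smooth affine complex variety of positive dimension which is not uniruled, and let $F=\CC(W)$. Let $\phi$ be a quadratic form in $\nu$ variables over $\CC[W]$, and let $b\in\CC[W]^\times$. Assume that, over $F$, the form $\phi$ is anisotropic and represents $b$.

Let $X$ be a proper, geometrically integral $K$-variety. Suppose that there is a smooth separated $O$-scheme $\mathcal U$ of finite type whose generic fibre is open in $X$ and whose special fibre is
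\[
U=\{(t,u)\in W\times\A^\nu : \phi_t(u)=b(t)\}.
\]
Then $X_{\overline K}$ is not $\A^1$-connected.
\end{proposition}

\begin{proof}
Gluing $X$ and $\mathcal U$ along $\mathcal U_K$ gives a separated $O$-scheme of finite type. Let $\mathcal X$ be a Nagata compactification of it. Its generic fibre is $X$, and $U$ is open in its special fibre $\mathcal X_0$. Let $\eta\in W(F)$ be the generic point, and let $S\subset U(F)$ be the set of points lying over $\eta$. By assumption, $S$ is not empty.

We claim that $S$ is a union of $R$-equivalence classes of $\mathcal X_0(F)$. Let $\gamma\colon\PP^1_F\to\mathcal X_0$ satisfy $\gamma(0)\in S$. On a dense open set we can write $\gamma=(t,u)$. The component $t$ is a rational map $W\times\PP^1\dashrightarrow W$ restricting to the identity on $W\times\{0\}$. Since $W$ is not uniruled, it does not depend on the second variable. Thus $u\in F(\PP^1)^\nu$ satisfies $\phi_\eta(u)=b$. If $u$ had a pole at $\infty$, its leading coefficient would be an isotropic vector of $\phi_\eta$ over $F$. Hence $u$ is regular at $\infty$, and $\gamma(\infty)\in S$. This proves the claim.

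By Hensel's lemma, a point of $S$ lifts to some $P\in\mathcal U(F[[\tau]])$. Let $Q$ be a smooth $\overline K$-point of $X$. Both are smooth points of $X$ over the field $\bigcup_eF((\tau^{1/e}))$, which contains $\overline K$. So they lift to a resolution of $X_{\overline K}$ which is an isomorphism over the smooth locus. If this resolution were universally $R$-trivial, $P$ and $Q$ would be $R$-equivalent on $X$ over some $F((\tau^{1/e}))$. By Lemma~\ref{lemma specialization} and the claim, the reduction of $Q$ would lie in $S$. But this reduction is defined over $\CC$, and $\eta$ is not.
\end{proof}

\section{Preliminaries on quadratic line complexes}
\label{section complexes}

The simplest way to impose a quadratic equation $q=0$ on $W$ would be to put the term $q^2$ into $f$. This is not allowed, since $w^2-q^2$ is isotropic. In this section we find a substitute.

\begin{lemma}
\label{lemma NL}
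Let $G$ be $\mathrm{Gr}(2,5)$ or $\mathrm{Gr}(2,6)$, and let $d=\dim G$. Let $\pi\colon Z\to G$ be the double cover branched along a very general quadric section $B$. Then every integral Hodge class in $H^d(Z,\ZZ)$ lies in $\pi^*H^d(G,\ZZ)$.
\end{lemma}

\begin{proof}
Let $j\colon G\setminus B\to G$ be the inclusion. There is an exact sequence
\[
0\to\ZZ\to\pi_*\ZZ\to j_!\mathcal L\to0,
\]
where $\mathcal L$ is a local system of rank one. As $G\setminus B$ is smooth and affine, it has the homotopy type of a CW complex of dimension at most $d$. So $H^i_c(G\setminus B,\mathcal L)\simeq H_{2d-i}(G\setminus B,\mathcal L)$ is zero for $i<d$ and torsion free for $i=d$. Hence $\pi^*$ is bijective in degrees below $d$, and $\pi^*H^d(G,\ZZ)$ is a primitive sublattice of the unimodular lattice $H^d(Z,\ZZ)$. The form on this sublattice is twice a unimodular form. Its orthogonal complement $V$ therefore consists of primitive cohomology classes and satisfies
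\begin{equation}
\label{equation discriminant}
V^\vee/V\simeq(\ZZ/2)^{b_d(G)}.
\end{equation}
It suffices to show that $V_\QQ$ has no nonzero Hodge class.

We follow the usual proof of the Noether--Lefschetz theorem \cite[Expos\'es XVII--XIX]{SGA7}. The discriminant in $H^0(G,\mathcal O(2))$ is an irreducible hypersurface, and over its general point $Z$ has one ordinary double point. So the monodromy group is generated by the reflections in the vanishing cycles. These lie in $V$, have square $\pm2$, and form one orbit up to sign. The total space of the family of all double covers is an affine bundle over the total space of $\mathcal O_G(1)$. It is therefore smooth, with the cohomology of $G$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Deligne}, $V_\QQ$ has no nonzero invariants.

It follows that every nonzero vector of $V_\QQ$ pairs nontrivially with some vanishing cycle. Thus the vanishing cycles span $V_\QQ$, and every nonzero subrepresentation contains one of them, hence all. So $V_\QQ$ is irreducible. For very general $B$ the Hodge classes form a subrepresentation. It remains to exclude that all of $V$ consists of Hodge classes.

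If $G=\mathrm{Gr}(2,5)$, then $Z$ is a Gushel--Mukai sixfold, and $h^{4,2}(Z)=1$ by \cite[Proposition 3.1]{DK}. Let $G=\mathrm{Gr}(2,6)$. If $V$ consisted of Hodge classes, it would be definite by the Hodge--Riemann relations. The vanishing cycles would then generate an irreducible root lattice $V_0$ of type $A$, $D$ or $E$, of finite index in $V$. The group $V_0^\vee/V_0$ is generated by two elements, and so is its subquotient $V^\vee/V$. This contradicts \eqref{equation discriminant}, as $b_8(\mathrm{Gr}(2,6))=3$.
\end{proof}

\begin{proposition}
\label{proposition block}
Let $A$ be a very general quadratic form on $\bigwedge^2\CC^6$. For $s=(1,s_1,\dots,s_5)$ and $v=(0,v_1,\dots,v_5)$, put
\[
\psi_s(w,v)=A(s\wedge v)-w^2 .
\]
Then the form $\psi_s|_{s_5=0}$ in the six variables $w,v_1,\dots,v_5$ is anisotropic over $\CC(s_1,\dots,s_4)$.
\end{proposition}

\begin{proof}
Let $H\subset\PP^5$ be the hyperplane $s_5=0$. Let $G$ and $G'$ be the Grassmannians of lines in $\PP^5$ and in $H$, and let $Z$ and $Z'$ be their double covers defined by $A$. The variety
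\[
\widetilde G=\{(p,\ell)\in H\times G: p\in\ell\}
\]
is the blowup of $G$ along $G'$, which has codimension $2$. It is also a $\PP^4$-bundle over $H$. Let $\pi\colon\widetilde Z\to\widetilde G$ be the induced double cover. Then $\widetilde Z$ is the blowup of $Z$ along $Z'$, and its generic fibre over $H$ is the quadric defined by our form.

We have $H^8(\widetilde Z,\ZZ)=H^8(Z,\ZZ)\oplus H^6(Z',\ZZ)$, compatibly with Hodge structures and with the corresponding decomposition for $\widetilde G$. By Lemma~\ref{lemma NL}, every algebraic class in this group has the form $\pi^*\gamma$ with $\gamma$ integral. If $\Pi$ is the class of a fibre of $\widetilde G\to H$, then $\pi^*\gamma\cdot\pi^*\Pi=2\,\gamma\cdot\Pi$ is even. Hence $\widetilde Z\to H$ has no rational section.
\end{proof}

We fix such a form $A$ for the rest of the paper.

\section{The construction near the threshold}
\label{section construction}

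The aim of this section is to prove Proposition~\ref{proposition construction} below.

\begin{notation}
\label{notation coordinates}
Let $r=n+1-c$, and assume that $c,r\geq6$.
\begin{enumerate}[label=$(\alph*)$]
\item The coordinates on $\PP^n$ are $x_0,\dots,x_{c-1},y_0,\dots,y_{r-1}$, with $\Lambda=\{x=0\}$. We work in the chart $x_0=1$, and still count $1$ as an $x$-coordinate.
\item $\mathcal B$ is the span of the products of an $x$-coordinate with an arbitrary coordinate. The product of two elements of $\mathcal B$ lies in $\mathcal P_{n,c}$.
\item Given six distinct $x$-coordinates $s_0=1,s_1,\dots,s_5$, we put $v_i=y_i-s_iy_0$. Then $A(s\wedge v)=A(s\wedge(y_0,\dots,y_5))$ lies in $\mathcal P_{n,c}$.
\end{enumerate}
\end{notation}

\begin{proposition}
\label{proposition construction}
There is a constant $C_0>0$ with the following property. Suppose that $c$ is sufficiently large and
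\begin{equation}
\label{equation range}
2c^{4/3}\leq r\leq\binom c2-C_0c^{2/3}.
\end{equation}
Then there is a torus $T$ whose coordinates are some of the $x$-coordinates, among them $s_1,\dots,s_5$, with the following data. Let $\mathcal R$ be the coordinate ring of the chart, with the coordinates of $T$ inverted. For $1\leq\alpha\leq N$ there are $\rho_\alpha\in\mathcal R$, $q_\alpha,q'_\alpha\in\mathcal B$ and characters $a_\alpha,a'_\alpha$ of $T$ such that:
\begin{enumerate}[label=$(\alph*)$]
\item For some $l$, the ring $\mathcal R$ is the polynomial ring over $\CC[T]$ on $v_1,\dots,v_5,\rho_1,\dots,\rho_{N-l}$. The last $l$ of the $\rho_\alpha$ lie in $\CC[T]$ and define a smooth subscheme $W'\subset T$ of codimension $l$.
\item Modulo $(v_1,\dots,v_5,\rho_1,\dots,\rho_{\alpha-1})$, we have $q_\alpha\equiv a_\alpha\rho_\alpha$ and $q'_\alpha\equiv a'_\alpha\rho_\alpha$.
\item Put $b_\alpha=a_\alpha a'_\alpha$. Then $b_1=s_2s_5$, and $W'$ has a component $W$ of positive dimension which is not uniruled and such that $\psi_s\perp\langle b_1,\dots,b_N\rangle$ is anisotropic over $\CC(W)$.
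\end{enumerate}
\end{proposition}

\begin{notation}
\label{notation torus}
Let $k=\lceil c^{1/3}\rceil$, and write $c=m+h$ with $m=kl$ and $k<h\leq2k$. We take $c$ so large that $k\geq6$ and $l\geq16$. Label $m$ of the $x$-coordinates as $t_i$, for $i\in\ZZ/m$, in such a way that $t_{4k}=x_0=1$. The other $t_i$ are the coordinates of $T$. Put
\[
s_j=t_{(4+2j)k}\qquad(0\leq j\leq5).
\]
We also write $\theta_{-1}=s_5$, and $\theta_j=t_j$ for $0\leq j\leq h$. Distances between indices are measured in the cycle $\ZZ/m$.
\end{notation}

We define the $\rho_\alpha$ one at a time. At each stage, congruences are taken modulo the $v_i$ and the $\rho_\alpha$ already defined. We say that a coordinate has \emph{value} $\chi\in\CC[T]$ if it is congruent to $\chi$.

To \emph{assign} a value $\chi$ to a new coordinate $z$ is to put $\rho_\alpha=z-\chi$. A \emph{multiplier} for this assignment is a character $a$ such that $az$ and $a\chi$ are both congruent to elements of $\mathcal B$. Any two multipliers $a_\alpha,a'_\alpha$ give $q_\alpha,q'_\alpha$ as in Proposition~\ref{proposition construction}$(b)$. The condition on $az$ holds if $a$ is the value of an $x$-coordinate. It also holds if $z$ is an $x$-coordinate and $a$ is the value of any coordinate.

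\medskip
\noindent\textbf{Step 1: the initial values.}
We make the following assignments, row by row and in increasing order of $j$.
\[
\begin{array}{l|l|l|l|l}
\text{coordinate}&\text{value}&\text{range}&\text{multipliers}&b_\alpha\text{ modulo squares}\\ \hline
y_0&s_5&&s_2,\ s_5&s_2s_5\\
\text{a new }y&s_5t_j&0\leq j\leq h&s_1,\ \theta_{j-1}&s_1\theta_{j-1}\\
\text{a new }y&t_{j-1}t_j&1\leq j\leq h&1,\ \theta_{j-2}&s_0\theta_{j-2}\\
\text{a new }x&s_5/t_j&1\leq j\leq h&s_5t_j,\ t_{j-1}t_j&s_5t_{j-1}
\end{array}
\]
After the first row, $y_i$ has value $s_5s_i$ for $0\leq i\leq5$. The multipliers in the second row are valid because $s_5s_1$ and $s_5\theta_{j-1}$ are already values. Those in the third row are valid because $\theta_{j-2}t_{j-1}$ is already a value. In the last row, the two products $a\chi$ are $s_5^2$ and $s_5t_{j-1}$. All the $x$-coordinates now have values.

\medskip
\noindent\textbf{Step 2: moving the denominators.}
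Put $P_1=s_5$ and $P_{i+1}=P_it_{i+k+1}/t_i$ for $1\leq i\leq m$. We arrange inductively that
\begin{equation}
\label{equation window}
P_i/t_j\ \text{ is a value for }\ i\leq j\leq i+k .
\end{equation}
This holds for $i=1$ by Step 1. Suppose that it holds for some $i\leq m$. Then $P_{i+1}/t_{i+k+1}=P_i/t_i$ is already a value. For $i<j\leq i+k$, assign $P_{i+1}/t_j$ to a new $y$-coordinate, with multipliers $t_i$ and $t_j$. These are valid since
\[
t_i\cdot\frac{P_{i+1}}{t_j}=t_{i+k+1}\cdot\frac{P_i}{t_j},\qquad
t_j\cdot\frac{P_{i+1}}{t_j}=t_{i+k+1}\cdot\frac{P_i}{t_i}.
\]
Here $b_\alpha=t_it_j$.

\medskip
\noindent\textbf{Step 3: the remaining coordinates.}
Assign the value $0$ to each remaining $y$-coordinate. The values of any two $x$-coordinates are valid multipliers. We will choose them at the end of the section.

\medskip
\noindent\textbf{Step 4: the equations of $W'$.}
For $i=k,2k,\dots,lk$, let $e_i$ be a general linear combination of the characters
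\begin{equation}
\label{equation cut}
1,\qquad \frac{t_{j+1}}{t_j}\quad(i<j\leq i+k),\qquad
\frac{t_{i+3k+4}}{t_{i+1}},\qquad \frac{t_{i+6k+5}}{t_{i+2}} .
\end{equation}
The $e_i$ are the last $l$ of the $\rho_\alpha$. Each character in \eqref{equation cut} has the form $t_{j'}/t_j$ with $i<j\leq i+k$. By \eqref{equation window}, both $P_ie_i$ and $P_{i+1}e_i$ are therefore congruent to elements of $\mathcal B$. We take $a_\alpha=P_i$ and $a'_\alpha=P_{i+1}$, so that $b_\alpha=t_it_{i+k+1}$ modulo squares.

\begin{lemma}
\label{lemma not uniruled}
The scheme $W'=\{e_k=e_{2k}=\dots=e_{lk}=0\}\subset T$ is smooth of codimension $l$, and none of its components is uniruled.
\end{lemma}

\begin{proof}
This is Khovanskii's adjunction argument \cite{Khovanskii}. Choose a smooth projective toric compactification $\overline T$ on which each of the linear systems \eqref{equation cut} is free. The system containing $e_i$ has class $\sum_E\mu_{i,E}E$. Here $E$ runs over the boundary divisors, and $\mu_{i,E}\geq0$ is the largest order of a pole along $E$ among the characters \eqref{equation cut}.

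The characters $t_{j+1}/t_j$, for $j\in\ZZ/m$, generate the character lattice and have product $1$. So one of them has a pole along any given $E$, and $\sum_i\mu_{i,E}\geq1$. By Bertini's theorem, the intersection of general members of our linear systems is smooth of codimension $l$ and has no component in the boundary. Its canonical class is the restriction of $\sum_E(\sum_i\mu_{i,E}-1)E$. This is effective on every component.
\end{proof}

We now keep track of square classes. For $i$ divisible by $k$, let $\xi_i$ be the ratio of the last two characters in \eqref{equation cut}, and put
\[
J_i=\{i+1,\ i+2,\ i+3k+4,\ i+6k+5\}.
\]
The sets $J_i$ are pairwise disjoint and contain no multiple of $k$. Let $M$ be the character lattice of $T$, and let $\overline M$ be its quotient by the squares and the $\xi_i$. The rule $t_i/t_j\mapsto\{i,j\}$ identifies $\overline M$ with the group of even subsets of $\ZZ/m$, under symmetric difference, modulo the $J_i$. Let $\overline M_0\subset\overline M$ be the subgroup generated by $s_1,\dots,s_4$.

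\begin{lemma}
\label{lemma anisotropy}
There is a component $W$ of $W'$ with the following property. If the characters $b_1,\dots,b_N$ have pairwise distinct classes in $\overline M\setminus\overline M_0$, then $\psi_s\perp\langle b_1,\dots,b_N\rangle$ is anisotropic over $\CC(W)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of those $t_j$ with $j\not\equiv4\pmod k$ which are not among $s_0,\dots,s_4$. Then $s_1,\dots,s_4$, the $\xi_i$ and $\Sigma$ form a basis of $M$. Define $\omega\colon M\to\ZZ$ by
\[
\omega(t_j)=\begin{cases}1&\text{if }j\equiv1,2\pmod k,\\-1&\text{if }j\equiv4,5\pmod k,\\0&\text{otherwise.}\end{cases}
\]
It vanishes on the $s_j$ and the $\xi_i$. It equals $-2$ on the last two characters in \eqref{equation cut}, and it is at least $-1$ on the others.

Let $\Gamma$ be the free abelian group on $\Sigma$. Order it first by $\omega$ and then lexicographically, so that $s_5$ is positive. Put $F_0=\CC(s_1,\dots,s_4)$. The field of Hahn series $\Omega=F_0((\Gamma))$ is henselian, with value group $\Gamma$ and residue field $F_0$.

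Regard the equations $e_i=0$ as equations over $\Omega$ in the unknowns $\xi_i$. After division by the last character in \eqref{equation cut}, they read
\[
\lambda_i\xi_i+\lambda'_i+\varepsilon_i(\xi)=0 .
\]
Here $\lambda_i,\lambda'_i\in\CC^\times$, and $\varepsilon_i$ is a Laurent polynomial with coefficients in the maximal ideal. By Hensel's lemma, there is a solution in units with residues $-\lambda'_i/\lambda_i$. These units are squares in $\Omega$. The resulting point of $W'(\Omega)$ has $\dim T-l$ algebraically independent coordinates. So it gives an embedding $\CC(W)\subset\Omega$ for a component $W$ of $W'$.

Modulo squares in $\Omega$, the $b_\alpha$ are distinct squarefree monomials in $s_1,\dots,s_4$ and $\Sigma$, each of which involves $\Sigma$. Thus, over $\Omega$, our form becomes
\[
\psi_s\perp\sigma_1\phi_1\perp\dots\perp\sigma_e\phi_e .
\]
The $\sigma_j$ are distinct nontrivial squarefree monomials in $\Sigma$. Each $\phi_j$ is diagonal, with distinct squarefree monomials in $s_1,\dots,s_4$ as entries, so it is anisotropic over $F_0$. The form $\psi_s$ has integral coefficients, and its reduction is anisotropic by Proposition~\ref{proposition block}. Hence, on nonzero vectors, the different summands take nonzero values whose valuations lie in different classes of $\Gamma/2\Gamma$. Such values cannot add up to zero.
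\end{proof}

\begin{lemma}
\label{lemma classes}
There is a set $\mathcal G\subset\overline M\setminus\overline M_0$ such that:
\begin{enumerate}[label=$(\alph*)$]
\item each element of $\mathcal G$ is the class of a product of the values of two $x$-coordinates;
\item $|\mathcal G|\geq\binom c2-O(k^2+l)$, with an absolute implied constant;
\item the $b_\alpha$ of Steps 1, 2 and 4 have pairwise distinct classes, all in $\mathcal G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E\subset\ZZ/m$ be the union of $\{0,\dots,h\}$, the sets $J_i$ meeting $\{0,\dots,h\}$, and the indices of $s_0,\dots,s_5$. Then $|\mathcal E|\leq4(h+1)+6$. Let $\mathcal G$ consist of the classes of the following products:
\begin{enumerate}[label=(\roman*)]
\item $t_jt_{j'}$ for $j\neq j'$, omitting the ten pairs among $s_0,\dots,s_4$ and, in each $J_i$, the five pairs other than $\{i+1,i+2\}$;
\item $(s_5/t_j)\,t_{j'}$ for $1\leq j\leq h$ and $j'\notin\mathcal E$.
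\end{enumerate}
Two different pairs have the same class only if they are complementary in some $J_i$. So the classes in (i) are distinct. A class in (ii) is represented by $j$, $j'$ and the indices of $s_0$ and $s_5$. No two of these four indices lie in the same $J_i$. So this class is not that of a pair, and it determines $j$ and $j'$.

Each of these representatives has between one and three elements outside the indices of $s_0,\dots,s_4$. Those elements cannot form a union of sets $J_i$, so no class lies in $\overline M_0$. We obtain
\[
|\mathcal G|=\binom m2-10-5l+h(m-|\mathcal E|).
\]
Since $\binom c2=\binom m2+hm+\binom h2$, this proves $(b)$.

Each $b_\alpha$ in Steps 1, 2 and 4 is represented by a pair of indices, and within each step the pairs are distinct. The distance between the two indices is at least $2k$ in Step 1, at most $k$ in Step 2, and $k+1$ in Step 4. So all these pairs are distinct. Every pair omitted in (i) has distance at least $2k$, so none of them occurs in Step 2 or 4. A pair in Step 1 contains a multiple of $k$, so it does not lie in any $J_i$, and it is not a pair among $s_0,\dots,s_4$. This proves $(c)$.
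\end{proof}

\subsection*{Proof of Proposition \ref{proposition construction}}
Steps 1 and 2 involve $r_0=mk+2h+7$ of the $y$-coordinates, counting $y_0,\dots,y_5$. Since $r_0\leq ck\leq2c^{4/3}\leq r$, there are enough coordinates. Steps 1, 2 and 4 use $mk+3h+2+l$ elements of $\mathcal G$. By Lemma~\ref{lemma classes}$(a)$, the multipliers in Step 3 can be chosen to give $r-r_0$ further distinct elements of $\mathcal G$, provided that
\[
r\leq|\mathcal G|+5-h-l .
\]
As $k^2+l=O(c^{2/3})$, this follows from \eqref{equation range} and Lemma~\ref{lemma classes}$(b)$ for a suitable $C_0$.

Apart from the $t_i$ and $y_1,\dots,y_5$, every coordinate has been assigned a value exactly once. Together with Lemma~\ref{lemma not uniruled}, this gives $(a)$. Part $(b)$ holds by construction. Part $(c)$ follows from Lemmas~\ref{lemma not uniruled} and~\ref{lemma anisotropy}, since $\dim W=m-1-l>0$. \qed

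\section{Proof of the main results}
\label{section proofs}

We first assemble the data of the previous section into a degeneration.

\begin{theorem}
\label{theorem degeneration}
Suppose that $c'$ is sufficiently large and that the pair $(c',\,n+1-c')$ satisfies \eqref{equation range}. Let $c'\leq c\leq n+1$, and let $f\in\mathcal P_{n,c}$ be very general. Then neither $D_f$ nor $H_f$ is $\A^1$-connected.
\end{theorem}

\begin{proof}
Choose nested linear subspaces, so that $\mathcal P_{n,c'}\subset\mathcal P_{n,c}$, and apply Proposition~\ref{proposition construction} to $c'$. Let $g\in\mathcal P_{n,c}\otimes O$ have coefficients which are algebraically independent over $\CC(\tau)$. Put
\[
f_\tau=A(s\wedge v)+\sum_{\alpha=1}^N\tau^{2\alpha}q_\alpha q'_\alpha-\tau^{2N+2}b_1+\tau^{2N+3}g\ \in\ \mathcal P_{n,c}\otimes O .
\]
The coefficients of $f_\tau$ are algebraically independent over $\QQ$. The fields $\CC$ and $\overline K$ are algebraically closed of the same uncountable cardinality. So some field isomorphism $\CC\simeq\overline K$ takes $f$ to $f_\tau$, and it suffices to treat $f_\tau$ over $\overline K$.

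Introduce variables $v'_1,\dots,v'_5,u_1,\dots,u_N$, and let $\mathcal Z$ be the spectrum of the quotient of $(\mathcal R\otimes O)[v',u]$ by the relations
\[
v_i=\tau^{N+1}v'_i,\qquad \rho_\alpha=\tau^{N+1-\alpha}u_\alpha .
\]
Its generic fibre is $\operatorname{Spec}(\mathcal R\otimes K)$, which is open in $\PP^n_K$. By Proposition~\ref{proposition construction}$(a)$, all but the last $l$ relations eliminate variables. The last $l$ reduce modulo $\tau$ to the equations of $W'$, whose differentials are independent along $W'$. Hence $\mathcal Z$ is smooth over $O$, with special fibre $W'\times\A^{5+N}$. We remove from this fibre the components not lying over $W$.

On $\mathcal Z$, the functions $v_1,\dots,v_5,\rho_1,\dots,\rho_{\alpha-1}$ are divisible by $\tau^{N+2-\alpha}$. Proposition~\ref{proposition construction}$(b)$ therefore gives
\[
\tau^{2\alpha}q_\alpha q'_\alpha\equiv\tau^{2N+2}b_\alpha u_\alpha^2\pmod{\tau^{2N+3}} .
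\]
So $\widetilde f=\tau^{-2N-2}f_\tau$ is regular on $\mathcal Z$, and
\[
\widetilde f\equiv A(s\wedge v')+\sum_\alpha b_\alpha u_\alpha^2-b_1\pmod\tau .
\]

Let $\mathcal U\subset\mathcal Z\times\A^1$ be defined by $w'^2=\widetilde f$. The substitution $w=\tau^{N+1}w'$ identifies its generic fibre with an open subset of $D_{f_\tau}$. Its special fibre is given over $W$ by
\[
\psi_s(w',v')+\sum_\alpha b_\alpha u_\alpha^2=b_1 .
\]
Since $b_1$ is a unit, Euler's identity shows that $\mathcal U$ is smooth over $O$ along this fibre. We replace $\mathcal U$ by its smooth locus. The form on the left represents $b_1$, and it is anisotropic over $\CC(W)$ by Proposition~\ref{proposition construction}$(c)$. Proposition~\ref{proposition criterion} now shows that $D_{f_\tau}$ is not $\A^1$-connected over $\overline K$.

For $H_{f_\tau}$, use $\{\widetilde f=0\}\subset\mathcal Z$ instead. Its special fibre is obtained by setting $w'=0$ above. The resulting subform is still anisotropic and still represents $b_1$.
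\end{proof}

\subsection*{Proofs of Theorem \ref{theorem double} and Theorem \ref{theorem quartic}}

We begin with rationality. Let $r=n+1-c$. Projection from $\Lambda$ makes $D_f$ and $H_f$ birational to quadrics over $\CC(\PP^{c-1})$. These quadrics are smooth for very general $f$, since they are smooth for $f=x_0^4+x_0^2\sum y_i^2$. It is therefore enough to find a rational point on them.

Let $q(x;y)$ be the part of $f$ of degree $2$ in $y$. For a vector $y\in\CC^r$ and a linear form $\ell(x)$, the identity $q(x;y)=\ell(x)^2$ amounts to $\binom{c+1}{2}$ homogeneous equations in $r+c=n+1$ unknowns. If $\binom{c+1}{2}\leq n$, it has a nonzero solution. This gives a rational point at infinity on the quadric $w^2=f$, so $D_f$ is rational. If $\binom{c+1}{2}\leq n-c=r-1$, the identity $q(x;y)=0$ has a nonzero solution, so $H_f$ is rational.

Next, let $c'$ be the least integer with $\binom{c'+1}{2}\geq n+2C_0n^{1/3}$. Then $c'\sim\sqrt{2n}$ as $n\to\infty$. So for all $n$ beyond some $n_0$, the integer $c'$ is large and
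\[
2c'^{4/3}\leq n+1-c'\leq\binom{c'}{2}+1-2C_0n^{1/3}\leq\binom{c'}{2}-C_0c'^{2/3}.
\]
Choose $C\geq2C_0$ so large that $\binom{n+2}{2}<n+Cn^{1/3}$ for $1\leq n\leq n_0$. If $c\leq n+1$ and $\binom{c+1}{2}\geq n+Cn^{1/3}$, then $n>n_0$ and $c\geq c'$. By Theorem~\ref{theorem degeneration}, neither $D_f$ nor $H_f$ is $\A^1$-connected.

Finally, parts $(a)$ and $(b)$ of Theorem~\ref{theorem double} cover every $c$ unless a triangular number lies strictly between $n$ and $n+Cn^{1/3}$. The number of such $n\leq L$ is $O(L^{1/2}\cdot L^{1/3})$, so they form a set of density zero. The last assertion of Theorem~\ref{theorem double} now follows from the implications recalled in Section~\ref{section R}. \qed

\end{document}
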